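\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,url}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ha}{\mathcal{H}^{d-1}}
\newcommand{\Cp}{\operatorname{Cap}}
\newcommand{\dist}{\operatorname{dist}}

\title{Brownian twisting at the exit point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Burdzy showed in 1990 that the directions from which planar Brownian motion
approaches its exit point from a domain form a circle or a semicircle, a
probabilistic form of McMillan's twist point theorem. He asked whether they
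form a sphere or a hemisphere in higher dimensions. We prove that they do, for
every open set in every dimension $d\geq3$. We also identify the two cases:
the hemisphere occurs exactly on the rectifiable part of harmonic measure.
Conformal mapping is replaced by Green function estimates, applied one scale at
a time.
\end{abstract}

\noindent{\small\textit{MSC:} Primary 60J65, 31B15; secondary 60J45, 28A75.\\
\textit{Keywords:} Brownian motion, twist points, duality, time reversal,
harmonic measure, Lipschitz domains, rectifiability.}

\section{Introduction}

Let $X=(X_t,t\geq0)$ be a Brownian motion in $\R^d$, issued from a point of an
open set $D$, and let $\tau=\inf\{t\geq0:X_t\notin D\}$. On $\{\tau<\infty\}$
we may take polar coordinates centred at the exit point, with angular part
\[
\Theta_t=\frac{X_t-X_\tau}{|X_t-X_\tau|}\in\Sp_{d-1},\qquad t<\tau .
\]
The set $\A$ of limit points of $\Theta_t$ as $t\uparrow\tau$ is called the set
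of \emph{asymptotic directions of approach}. For a half-space it is a closed
hemisphere. A rough boundary can make the path twist around its endpoint, and
so produce a larger set.

In the plane, the subject goes back to McMillan \cite{McM}. His theorem says
that, with respect to harmonic measure, almost every boundary point of a simply
connected domain either has an inner tangent or is a twist point, meaning that
every curve approaching it winds unboundedly in both directions. A stochastic
proof was given by O'Neill \cite{ON}. The counterpart for the Brownian path is
due to Burdzy \cite{Bu90}, and we quote it as it is formulated in \cite{BuOP}.

\begin{theo}[Planar directions of approach]\label{planar}
If $d=2$, then $\A$ is almost surely a circle or a semicircle.
\end{theo}

Problem 1 in Burdzy's list of open problems \cite{BuOP}, the
\emph{probabilistic version of McMillan's theorem in higher dimensions}, asks
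whether the same dichotomy holds for every open set when $d>2$. We know of no
earlier answer.

There are two sources of difficulty. First, the dichotomy is false for general
stopping times, since at some of them the whole past of the path lies in a
wedge of opening less than $\pi$ with its edge through the current position;
see \cite{LG}. Second, much of the planar theory of harmonic measure fails in
space. Harmonic measure can have dimension greater than $d-1$ (Wolff
\cite{Wo}), and for a topological ball it can charge a subset of a plane with
zero area (Wu \cite{Wu}). The closest positive results are analytic. Akman,
Azzam and Mourgoglou \cite{AAM} extend the part of McMillan's theorem that
concerns cone points, under a thickness assumption on the complement of the
domain. Azzam et al.\ \cite{seven} show that harmonic measure is rectifiable on
any set of finite area on which it is absolutely continuous. These results do
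not describe the directions taken by the path.

Our main theorem answers Burdzy's question, with no assumption on $D$.

\begin{theo}[Sphere or hemisphere]\label{main}
Suppose that $d\geq3$ and that $X$ is issued from a point of an open set
$D\subset\R^d$. Almost surely on $\{\tau<\infty\}$, the set $\A$ is either
$\Sp_{d-1}$ or a closed hemisphere.
\end{theo}

The exit point alone decides which case occurs. To state this, write $\Ha$ for
$(d-1)$-dimensional Hausdorff measure. A \emph{Lipschitz graph} is the graph of
a Lipschitz function on $\R^{d-1}$ in some orthonormal coordinates, and a
\emph{Lipschitz domain} will mean the open region below such a graph. A finite
measure is \emph{rectifiable} if it is absolutely continuous with respect to
$\Ha$ and is carried by countably many Lipschitz graphs.

Let $\omega$ be harmonic measure, the law of $X_\tau$ on $\{\tau<\infty\}$. The
Borel sets on which $\omega$ is rectifiable are stable under countable unions,
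so there is one of largest mass, which we call $\Sigma$. Every rectifiable
measure that is absolutely continuous with respect to $\omega$ is carried by
$\Sigma$. By Harnack's inequality, the same $\Sigma$ serves for all starting
points in a component of $D$. Two Lipschitz graphs have the same tangent plane
at $\Ha$-almost every common point, so $\Sigma$ has a well-defined tangent
plane at $\omega$-almost every one of its points.

\begin{theo}[Identification of the two cases]\label{which}
In the setting of Theorem \ref{main}, the following hold almost surely on
$\{\tau<\infty\}$.
\begin{enumerate}
\item[(i)] If $X_\tau\in\Sigma$, then $\A$ is a closed hemisphere whose equator
is parallel to the tangent plane of $\Sigma$ at $X_\tau$.
\item[(ii)] If $X_\tau\notin\Sigma$, then $\A=\Sp_{d-1}$.
\end{enumerate}
\end{theo}

By Preiss's density theorem \cite{Pr}, one may take for $\Sigma$ the set of $x$
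at which $r^{1-d}\omega(B(x,r))$ has a positive and finite limit as $r\to0$.
Reversing time, we also obtain the dichotomy for paths that leave a set.

\begin{theo}[Into and out of a closed set]\label{inout}
Suppose that $d\geq3$ and that $K\subset\R^d$ is closed. Almost surely, for
every endpoint $a\in(0,\infty)$ of every component $I$ of
$\{t>0:X_t\notin K\}$, the limit points of $(X_t-X_a)/|X_t-X_a|$ as $t\to a$
within $I$ form a sphere or a closed hemisphere.
\end{theo}

All three theorems rest on one estimate. For a unit vector $e$ and
$b\in(0,1)$, let $\Gamma_b=\bigcup_{\ell>0}B(\ell e,b\ell)$ be the open
circular cone with axis $e$ and half-angle $\arcsin b$. Fix
$\beta\in(0,1/200]$, put $\Gamma=\Gamma_{100\beta}$, and let
\[
\V=\{\tau<\infty\text{ and }X_t\in X_\tau+\Gamma\text{ for some }t<\tau\}.
\]
We write $\PP_z$ for the law of $X$ issued from $z$, $\tau_W$ for the exit time
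from an open set $W$, and $\sigma_r=\tau_{B(0,r)}$. The estimate says that, if
the path seldom visits the cone at its endpoint, then it is usually stopped at
the exit time from a fixed Lipschitz domain.

\begin{theo}[Cone avoidance]\label{quant}
Suppose that $d\geq3$ and $B(0,1)\subset D$. There is a Lipschitz domain
$\Omega\ni0$ such that
\[
\PP_0(\tau<\sigma_8,\ \tau\neq\tau_\Omega)\leq C\,\PP_0(\V),
\]
where $C$ depends only on $d$ and $\beta$.
\end{theo}

In a related setting, Kyprianou and Vakeroudis \cite{KV} treat
the windings of a stable process at the origin. They use Nagasawa's duality
\cite{N}, under which the reversed process is the Doob transform by the Green
function with pole at the starting point, and then follow the path on a
logarithmic scale. We use the symmetry of the Green function, an analytic form
of duality, to control how the path arrives near $X_\tau$. A
general open set has no scaling property, and we pass from scale to scale with a
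maximal function of the kind introduced by Peetre \cite{Pe}.

Some other ingredients have classical models. The domain $\Omega$ is a sawtooth
region, and Lemma \ref{carleson} is a substitute for Carleson's estimate
\cite{Ca} in the absence of Harnack chains. The combination of sawtooth regions
with martingale convergence is familiar from probabilistic proofs of local
Fatou theorems, such as that of Brossard \cite{Br}.

Section \ref{s2} derives three estimates from duality. In Section \ref{s3} we
construct $\Omega$ and prove Theorem \ref{quant}. Section \ref{s4} contains the
proofs of Theorems \ref{main}, \ref{which} and \ref{inout}.

\section{Brownian motion and duality}\label{s2}

From now on $d\geq3$ and $K=\R^d\setminus D$. Balls are open, $2Q$ is the ball
concentric with $Q$ of twice the radius, $|F|$ is Lebesgue measure, and
$T_F=\inf\{t\geq0:X_t\in F\}$. The letters $c,C$ denote positive constants that
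may change from line to line. They depend only on $d$ and $\beta$, unless a
subscript shows otherwise.

We recall some facts about Newtonian capacity; see \cite{PS}. On bounded Borel
sets, $\Cp$ is subadditive and continuous along increasing sequences, and
$\Cp(B(x,s))=Cs^{d-2}$. If $F$ is such a set and $Q$ is a ball of radius $s$,
then
\begin{equation}\label{hit}
\PP_z(T_F<\infty)\leq \frac{C\Cp(F)}{\dist(z,F)^{d-2}},\qquad
\frac1{|Q|}\int_Q\PP_z(T_F<\infty)\,{\rm d}z\leq \frac{C\Cp(F)}{s^{d-2}} .
\end{equation}
If moreover $F\subset Q$, then
\begin{equation}\label{hitlow}
\PP_z(T_F<\tau_{2Q})\geq c\Cp(F)s^{2-d},\qquad z\in Q.
\end{equation}
Finally, a measure carried by $Q$ whose Newtonian potential is at most $m$ on
$Q$ gives mass at most $Cm\Cp(F)$ to each Borel set $F\subset Q$.

Say that two balls $Q,Q'$ are \emph{$(\lambda,h)$-linked in $W$} if $W$ is a
bounded convex open set containing $2Q$ and $2Q'$, both radii lie in
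$[\lambda h,h]$, and the centres are at distance at most $h$. In that case $W$
contains the tube of radius $\lambda h$ around the segment from any
$z\in\overline Q$ to the centre of $Q'$. Following this tube and then using
\eqref{hitlow}, we get
\begin{equation}\label{link}
\PP_z(T_F<\tau_W)\geq c_\lambda\Cp(F)h^{2-d},
\qquad z\in\overline Q,\ F\subset Q'.
\end{equation}
If $|F|\geq|Q'|/4$, the second bound in \eqref{hit} shows that the right-hand
side is at least a positive constant depending only on $d$ and $\lambda$.

Let $G_D$ be the Green function of $D$, and put $g(z)=G_D(0,z)$ for $z\in D$
and $g=0$ on $K$. Thus $g$ is the occupation density of $(X_t,t<\tau)$ under
$\PP_0$. Killed Brownian motion is self-dual, so $g(z)=G_D(z,0)$, and $g$ is
also the excessive function that governs the reversed path. In particular, for
compact $F$,
\begin{equation}\label{dual}
g(z)\geq\EE_z[g(X_{T_F});\,T_F<\tau],\qquad z\in D .
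\end{equation}

Even a part of $K$ with very small capacity destroys pointwise lower bounds for
$g$. We therefore work with lower bounds in measure. For $m>0$, call a ball $Q$
\emph{$m$-filled} if $|\{z\in Q:g(z)\geq m\}|\geq|Q|/2$.

\begin{lem}\label{propag}
For each $\lambda\in(0,1)$ there are $c_\lambda,\delta_\lambda>0$ with the
following property. Suppose that $Q,Q'$ are $(\lambda,h)$-linked in $W$ and
that $\Cp(K\cap W)\leq\delta_\lambda h^{d-2}$. If $Q$ is $m$-filled, then $Q'$
is $c_\lambda m$-filled.
\end{lem}

\begin{proof}
Take a compact set $F\subset Q\cap\{g\geq m\}$ with $|F|\geq|Q|/4$. By
\eqref{link}, with the two balls exchanged, $\PP_z(T_F<\tau_W)\geq p$ for all
$z\in Q'$, where $p>0$ depends only on $d$ and $\lambda$. If $\delta_\lambda$
is small, \eqref{hit} and Markov's inequality give
$\PP_z(T_{K\cap W}<\infty)\leq p/2$ on at least half of $Q'$. Such points $z$
belong to $D$ and satisfy $\PP_z(T_F<\tau)\geq p/2$. By \eqref{dual},
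$g(z)\geq mp/2$.
\end{proof}

Define the measure
\[
\nu({\rm d}x)=\PP_0(\V,\ X_\tau\in{\rm d}x),
\]
whose total mass is $\PP_0(\V)$. We think of $e$ as pointing upwards. The next
lemma says that any part of $K$ below a filled ball contributes to $\nu$.

\begin{lem}\label{descent}
For each $\lambda\in(0,\beta]$ there are $c_\lambda,\delta_\lambda>0$ with the
following property. If $\Cp(K\cap B(x,\lambda h))\leq\delta_\lambda h^{d-2}$
and $B(x,\beta\lambda h)$ is $m$-filled, then
\[
\nu(B(x,2h))\geq c_\lambda\, m\Cp(K\cap B(x-he,5\beta h)).
\]
\end{lem}

\begin{proof}
Put
\[
Q=B(x,\beta\lambda h),\qquad Q'=B(x-\tfrac12\lambda he,\beta\lambda h),\qquad
Q''=B(x-he,5\beta h),
\]
and let $W\subset B(x,2h)$ be the convex hull of $2Q'\cup2Q''$. For $z\in Q$ we
have $z-2Q'\subset B(\frac12\lambda he,3\beta\lambda h)$ and
$z-2Q''\subset B(he,11\beta h)$. Both balls lie in the convex cone $\Gamma$, so
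$z-W\subset\Gamma$.

From any point of $Q$, the path reaches $\overline{Q'}$ before leaving
$B(x,\lambda h)$ with probability at least some $p=p(d,\beta)>0$. If
$\delta_\lambda$ is small, \eqref{hit} provides a compact set $F\subset Q$ with
$|F|\geq|Q|/4$ on which $g\geq m$ and
$\PP_z(T_{K\cap B(x,\lambda h)}<\infty)\leq p/2$. The strong Markov property
gives
\[
m|F|\leq\int_Fg(z)\,{\rm d}z\leq Ch^2\,\PP_0(T_F<\tau),
\]
so that $\PP_0(T_F<\tau)\geq c_\lambda mh^{d-2}$.

Now require the path to do three things in turn. It reaches $F$ before $\tau$.
It then reaches $\overline{Q'}$ without meeting $K$, which has conditional
probability at least $p/2$. Finally it hits $K\cap Q''$ before leaving $W$,
which has conditional probability at least $c_\lambda\Cp(K\cap Q'')h^{2-d}$ by
\eqref{link}. The first visit to $K$ then occurs during the third stage,
although perhaps not in $Q''$. Hence $X_\tau\in W$ and
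$X_{T_F}-X_\tau\in\Gamma$. Multiplying the three probabilities completes the
proof.
\end{proof}

The last estimate is a standard bound in the other direction.

\begin{lem}\label{upper}
Let $O\ni0$ be a bounded open set. Let $\gamma=G_O(0,\cdot)$, extended by zero,
and let $\mu$ be the law of $X_{\tau_O}$ under $\PP_0$. If $0\notin B(x,3s)$,
then
\[
\mu(F)\leq C\Cp(F)\sup_{B(x,3s)}\gamma
\qquad\text{for all Borel sets }F\subset B(x,s).
\]
Moreover, $\gamma(z)$ is at most the average of $\gamma$ over any ball centred
at $z$ whose closure avoids $0$.
\end{lem}

\begin{proof}
Write $G$ for the Green function of $\R^d$. The function
$G(0,\cdot)-\int G(y,\cdot)\mu({\rm d}y)$ is non-negative. It agrees with
$\gamma$ on $O$ and almost everywhere, and it is subharmonic off the origin
with Riesz measure $\mu$. This gives the second assertion. The Riesz
decomposition in $B(x,2s)$ shows that
$\int G_{B(x,2s)}(y,\cdot)\mu({\rm d}y)\leq\sup_{B(x,3s)}\gamma$. Since
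$G_{B(x,2s)}\geq cG$ on $B(x,s)\times B(x,s)$, the first assertion follows from
the fact recalled after \eqref{hitlow}.
\end{proof}

\begin{rem}
Lemmas \ref{descent} and \ref{upper} are both linear in capacity, so together
they compare an exit law with $\nu$. For this we need a ball that is filled at
a level comparable with the supremum of the Green function nearby. We shall
obtain one by stopping the path when it leaves a suitable subset $O$ of $D$.
\end{rem}

\section{The Lipschitz domain}\label{s3}

In this section $B(0,1)\subset D$. Put
\[
\eta=\PP_0(\V),\qquad \BB=B(0,8),\qquad R=200/\beta,\qquad
K_0=K\cap B(0,R).
\]
We use two small constants $0<\varepsilon\leq\delta$, depending only on $d$ and
$\beta$. The constant $\delta$ is chosen first, so that Lemmas \ref{carleson}
and \ref{key} hold; the requirements there do not involve $\varepsilon$. Then
$\varepsilon$ is chosen so that Lemma \ref{slack} holds. We may assume that
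$\eta$ is smaller than any given constant, since otherwise Theorem \ref{quant}
is trivial.

For $y\in\BB$ and $r>0$, consider the convex open sets
\[
S(y,r)=\bigcup_{\ell\geq0}B(y-\ell e,\,r+\beta\ell),\qquad
S'(y,r)=\bigcup_{\ell\geq0}B(y-\ell e,\,r/2+2\beta\ell).
\]
Both are downward cones with a rounded tip. The second has a smaller tip and a
wider opening. Call $(y,r)$ \emph{clear} if
\begin{equation}\label{clear}
\Cp(K_0\cap S(y,r)\cap B(y,t))\leq\delta t^{d-2}\qquad\text{for all }t\geq r.
\end{equation}
Let $r(y)$ be the largest $r\in(0,\beta/5]$ for which $(y,r)$ is clear, with
$r(y)=0$ if there is none. The largest value exists because capacity is
continuous along increasing sequences. Let $V$ be the set of $y\in\BB$ such
that $r(y)>0$ and
\begin{equation}\label{veryclear}
\Cp(K_0\cap S'(y,r(y))\cap B(y,t))\leq\varepsilon t^{d-2}
\qquad\text{for all }t\geq r(y).
\end{equation}
We shall not need measurability of $r(\cdot)$ or $V$. Define the open sets
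\[
U=\bigcup_{y\in V}B(y,r(y)/8),\qquad
\Omega=\bigcup_{y\in V}S(y,r(y)/8),\qquad O=(U\cap\BB)\setminus K .
\]

\begin{lem}\label{start}
If $\eta$ is small enough, then $B(0,3/4)\subset V$, and $\Omega$ is a
Lipschitz domain containing $U$.
\end{lem}

\begin{proof}
Let $|y|<3/4$ and $F=K_0\cap(S(y,\beta/5)\cup S'(y,\beta/5))$. Each point of
$F$ is at distance at least $1/4$ from $y$, and so belongs to
$B(y-\ell e,3\beta\ell)$ for some $\ell\in[1/5,2R]$. Thus $F$ is covered by at
most $C$ balls $B(y-he,5\beta h)$ with $h\in[1/5,2R]$.

Apply Lemma \ref{descent} to each of them, with $x=y$ and $\lambda=1/(16R)$.
Its hypotheses hold with $m=c$, because $B(y,\lambda h)\subset B(0,7/8)$, a
ball that misses $K$ and on which $g\geq G_{B(0,1)}(0,\cdot)\geq c$. We obtain
$\Cp(F)\leq C\eta$. Once $C\eta\leq\varepsilon(\beta/5)^{d-2}$, it follows that
$r(y)=\beta/5$ and $y\in V$.

The set $\Omega$ is therefore non-empty. It is open and bounded above in the
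direction $e$, and $\Omega-\Gamma_\beta\subset\Omega$. Such a set is the region
below a Lipschitz graph. The inclusion $U\subset\Omega$ is immediate.
\end{proof}

The gap between \eqref{clear} and \eqref{veryclear} lets us move the tip of a
cone.

\begin{lem}\label{slack}
If $\varepsilon/\delta$ is small enough, the following hold.
\begin{enumerate}
\item[(i)] Let $y\in V$, $\ell\geq0$ and
$z\in\BB\cap B(y-\ell e,r(y)/4+\beta\ell)$. Then $(z,r')$ is clear for
$r'=\min\{\beta/5,\,r(y)/4+\beta\ell\}$. In particular $r(z)\geq r(y)/4$, and
$r(\cdot)>0$ on $\Omega\cap\BB$.
\item[(ii)] We have $r(z)>0$ for every $z\in(\BB\cap\overline U)\setminus K$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The triangle inequality gives $S(z,r')\subset S'(y,r(y))$. Also
$r(y)\leq4r'$ and $|z-y|\leq Cr'$; when $r'=\beta/5$, use $|z-y|\leq16$. So for
$t\geq r'$ we have $B(z,t)\subset B(y,Ct)$ with $Ct\geq r(y)$. Hence
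\eqref{veryclear} implies \eqref{clear} for $(z,r')$.

(ii) Choose $y_n\in V$ with $|z-y_n|\leq r(y_n)/8+1/n$. If $r(y_n)$ does not
tend to zero, then $z\in B(y_n,r(y_n)/4)$ for some $n$, and (i) applies.

Otherwise $y_n\to z$. Choose $r\in(0,\beta/5]$ such that $B(z,3r/\beta)$ misses
$K$, and then $n$ such that $|z-y_n|\leq r$ and $r(y_n)\leq r$. The ball
$B(z-\ell e,r+\beta\ell)$ lies in $B(z,3r/\beta)$ if $\ell\leq2r/\beta$, and in
$S'(y_n,r(y_n))$ otherwise. Thus, for $t\geq r$,
\[
K_0\cap S(z,r)\cap B(z,t)\subset K_0\cap S'(y_n,r(y_n))\cap B(y_n,2t),
\]
and $(z,r)$ is clear.
\end{proof}

Let $\gamma$ and $\mu$ be the Green function and the exit law of $O$, as in
Lemma \ref{upper}. Then $\gamma\leq g$, and $\mu$ is carried by
$\{3/4\leq|z|\leq8\}$. For an exponent $N=N(d,\beta)$ fixed in the next proof,
define
\[
\Phi(y,t)=\sup_{|z|\geq1/2}\gamma(z)\Big(1+\frac{|z-y|}{t}\Big)^{-N},
\qquad y\in\BB,\ t>0 .
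\]
This quantity is positive and finite. For $t\leq2R$ we have
\begin{equation}\label{muupper}
\mu(F)\leq C\,\Phi(y,t)\Cp(F)\qquad\text{for all Borel sets }F\subset B(y,20t).
\end{equation}
Indeed, cover $F\cap\{|z|\geq3/4\}$ by at most $C$ balls of radius
$\min\{t,1/20\}$ centred in that set, and apply Lemma \ref{upper} to each.

The central step is a matching lower bound for $g$ on the balls
\[
Q(y,t)=B(y-te,\beta t/4).
\]

\begin{lem}\label{carleson}
There is $N=N(d,\beta)$ such that, if $\delta$ is small enough, $Q(y,t)$ is
$c\,\Phi(y,t)$-filled whenever $y\in\BB$ and $0<r(y)\leq t\leq1$.
\end{lem}

\begin{proof}
We first choose $N$. For $2r(y)\leq T\leq136/\beta$, the balls $Q(y,T)$ and
$Q(y,T/2)$ are $(\beta/8,T)$-linked in $S(y,r(y))\cap B(y,2T)\cap B(0,R)$. By
\eqref{clear} and Lemma \ref{propag}, there is $N=N(d,\beta)\geq1$ such that,
for all small $\delta$,
\begin{equation}\label{step}
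Q(y,T)\text{ is $m$-filled}\quad\Longrightarrow\quad
Q(y,T/2)\text{ is $2^{-N}m$-filled}.
\end{equation}
Next fix $\theta\in(0,1/200]$ so small that $\Lambda=(1+\theta)^N/(1-\theta)$
satisfies $4(\Lambda-1)\leq(\beta/4)^d$.

Choose $z\in O$ with $|z|\geq1/2$ such that
\begin{equation}\label{peak}
\gamma(z)(t/h)^N\geq(1-\theta)\Phi(y,t),\qquad\text{where }h=t+|z-y|\leq17.
\end{equation}
Put $s=\theta h<1/8$ and $Q=Q(z,s/2)$, and let
$Q^*=2Q=B(z-\frac12se,\beta s/4)\subset B(z,s)$. We claim that $Q^*$ is
$c\gamma(z)$-filled.

If $|z|<3/4$, this holds because $g\geq c$ on $B(0,7/8)$ and $\gamma(z)\leq C$.
If $|z|\geq3/4$, then \eqref{peak} and the definition of $\Phi$ give
$\gamma\leq\Lambda\gamma(z)$ on $B(z,s)$. Let $p$ be the proportion of $B(z,s)$
on which $\gamma<\gamma(z)/2$. The mean value inequality of Lemma \ref{upper}
yields $1\leq p/2+(1-p)\Lambda$, so that
\[
p\leq2(\Lambda-1)\leq\tfrac12(\beta/4)^d=\frac{|Q^*|}{2|B(z,s)|}.
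\]
As $g\geq\gamma$, the claim follows.

We now check that the cone below $z$ is clear at scale $h$. Since $z\in U$,
there is $y'\in V$ with $|z-y'|<r'/8$, where $r'=r(y')$. By Lemma
\ref{slack}(i), $(z,r'/4)$ is clear. Moreover $r'\leq8h$. This is obvious if
$|z-y|\geq r'/8$. If not, then $y\in B(y',r'/4)$, and Lemma \ref{slack}(i)
gives $r'/4\leq r(y)\leq t\leq h$.

Choose the integer $k\geq1$ such that $T=2^kt$ lies in $[4h/\beta,8h/\beta)$.
Then $2Q(y,T)\subset B(z-Te,\beta T)$. Consequently $Q^*$ and $Q(y,T)$ are
$(\beta^2\theta/64,\,2T)$-linked in
\[
S(z,r'/4)\cap B(z,2T)\cap B(0,R).
\]
Since $2T\geq r'/4$, the part of $K$ in this set has capacity at most
$\delta(2T)^{d-2}$. For small $\delta$, Lemma \ref{propag} shows that $Q(y,T)$
is $c\gamma(z)$-filled. After $k$ applications of \eqref{step}, $Q(y,t)$ is
filled at the level
\[
c\gamma(z)2^{-kN}\geq c\gamma(z)\Big(\frac{\beta t}{8h}\Big)^N
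\geq c\,\Phi(y,t),
\]
where the last inequality is \eqref{peak}.
\end{proof}

We can now charge to $\nu$ every part of $K_0$ that lies in $S'(y,r(y))$.

\begin{lem}\label{key}
Suppose that $\delta$ is small enough. Let $y\in\BB$ with $r=r(y)>0$, let
$\ell\geq0$, and let $w\in K_0\cap B(y-\ell e,r/2+2\beta\ell)$. Put $t=r+\ell$
and $h=r/1000+\ell/2$. Then $t\leq2R$ and
\[
\Phi(y,t)\Cp(K\cap B(w,\beta h))\leq C\,\nu(B(w,4h)).
\]
\end{lem}

\begin{proof}
Note that $2h\leq t\leq1000h$. From $|w|<R$ we get
$\ell\leq(R+9)/(1-2\beta)\leq1.02R$, and so $t\leq2R$. Write
$w=y-\ell e+v_1+v_2$ with $|v_1|\leq r/2$ and
$|v_2|\leq2\beta\ell\leq4\beta h$, and set
\[
x=w-v_2+he=y-\tfrac12\ell e+v_1+\tfrac1{1000}re .
\]
Then $B(w,\beta h)\subset B(x-he,5\beta h)$ and $B(x,2h)\subset B(w,4h)$.
Furthermore,
\[
B(x,\beta h)\subset B(y-\tfrac12\ell e,\,r+\tfrac12\beta\ell)
\subset W:=S(y,r)\cap B(y,2t)\cap B(0,R),
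\]
and $\Cp(K\cap W)\leq\delta(2t)^{d-2}$ by \eqref{clear}.

Let $t'=\min\{t,1\}\geq t/(2R)$. Since $\gamma$ vanishes outside $\BB$, we have
$\Phi(y,t)\leq17^N\Phi(y,t')$. So $Q(y,t')$ is $c\,\Phi(y,t)$-filled, by Lemma
\ref{carleson}. The balls $Q(y,t')$ and $B(x,\beta^2h)$ are $(c,4t)$-linked in
$W$. By Lemma \ref{propag}, $B(x,\beta^2h)$ is $c\,\Phi(y,t)$-filled as well.
Lemma \ref{descent} with $\lambda=\beta$ now gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
We show that the two sets
\[
Z_1=\{y\in\BB\setminus V:r(y)>0\},\qquad Z_2=K\cap V
\]
have outer $\mu$-measure at most $C\eta$.

Let $y\in Z_1$ and $r=r(y)$. For each $w\in K_0\cap S'(y,r)$ choose $\ell$ as
in Lemma \ref{key}, and let $h(w)$ be the corresponding value of $h$. It is
comparable with $r+|w-y|$. Hence, for each $j\geq0$, those $w$ with
$2^jr\leq r+|w-y|<2^{j+1}r$ are covered by at most $C$ of their own balls
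$B(w,\beta h(w))$. Suppose that
$\Cp(K\cap B(w,\beta h(w)))\leq\varepsilon'h(w)^{d-2}$ for every $w$. Then, for
all $s\geq r$,
\[
\Cp(K_0\cap S'(y,r)\cap B(y,s))
\leq C\varepsilon'\sum_{j\geq0:\,2^jr\leq2s}(2^jr)^{d-2}
\leq C_1\varepsilon's^{d-2}.
\]
For $\varepsilon'=\varepsilon/C_1$ this contradicts $y\notin V$. So some $w$
satisfies the reverse inequality. Apply Lemma \ref{key} to this $w$, and call
$t_y$ the resulting value of $t$. Since $B(w,4h)\subset B(y,4t_y)$, we get from
\eqref{muupper} that
\[
\mu(B(y,20t_y))\leq C\,\Phi(y,t_y)\,t_y^{d-2}\leq C\,\nu(B(y,4t_y)).
\]
By Vitali's covering lemma, there is a countable disjoint family of balls
$B(y,4t_y)$ whose fivefold enlargements cover $Z_1$. Summing over this family
bounds the outer measure of $Z_1$ by $C\eta$.

Next let $y\in Z_2$. Apply Lemma \ref{key} with $w=y$ and $\ell=0$, so that
$h=h_y=r(y)/1000$. Together with \eqref{muupper}, it gives
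\[
\mu(K\cap B(y,\beta h_y))\leq C\,\Phi(y,r(y))\Cp(K\cap B(y,\beta h_y))
\leq C\,\nu(B(y,4h_y)).
\]
Choose points $y_i\in Z_2$ such that the balls $B(y_i,\beta h_{y_i}/5)$ are
disjoint and the balls $B(y_i,\beta h_{y_i})$ cover $Z_2$. If
$B(y_i,4h_{y_i})$ meets $B(y_j,4h_{y_j})$ and $r(y_j)\leq r(y_i)$, then
$|y_i-y_j|<r(y_i)/4$, and so $r(y_j)\geq r(y_i)/4$ by Lemma \ref{slack}(i).
Comparing volumes, we see that no point belongs to more than $C$ of the balls
$B(y_i,4h_{y_i})$. Summing over $i$ bounds the outer measure of $Z_2$ by
$C\eta$.

Finally, suppose that $\tau<\sigma_8$ and that $z=X_{\tau_O}$ lies outside
$Z_1\cup Z_2$. Since $\tau_O\leq\tau$, we have $z\in\BB\cap\overline U$. Since
$V\setminus K\subset O$ and $z\notin O\cup Z_2$, we have $z\notin V$. As
$z\notin Z_1$, it follows that $r(z)=0$. Lemma \ref{slack}(ii) now gives
$z\in K$, so that $\tau=\tau_O$. Lemma \ref{slack}(i) gives $z\notin\Omega$,
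and because $O\subset\Omega$ this means that $\tau_\Omega=\tau_O$. Thus
$\tau=\tau_\Omega$ on $\{\tau<\sigma_8\}$, outside an event of probability at
most $C\eta$.
\end{proof}

\section{Directions of approach}\label{s4}

Let $\tau_n$ be the exit times from an increasing sequence of bounded open sets
that exhaust $D$ and have their closures in $D$. Then $\tau_n<\tau$ and
$\tau_n\uparrow\tau$. Call an event $\mathcal E$, determined by
$(X_t,t<\tau)$, \emph{hereditary} if, whenever a path belongs to $\mathcal E$,
so do its shifts $X_{s+\cdot}$ for all $s<\tau$.

\begin{lem}\label{levy}
Let $\mathcal E$ be hereditary and put $u(z)=\PP_z(\mathcal E)$. Almost surely
on the event that $X_{s+\cdot}\in\mathcal E$ for some $s<\tau$, we have
$u(X_{\tau_n})\to1$.
\end{lem}

\begin{proof}
The event in question is the union of the events
$\mathcal E_k=\{X_{\tau_k+\cdot}\in\mathcal E\}$. Each of them belongs to
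$\bigvee_n\mathcal F_{\tau_n}$, where $(\mathcal F_t)$ is the natural
filtration. For $n\geq k$ we have $\mathcal E_k\subset\mathcal E_n$, and hence
$\PP_z(\mathcal E_k\mid\mathcal F_{\tau_n})\leq u(X_{\tau_n})$. Now apply
L\'evy's zero--one law.
\end{proof}

We use two classical results about a Lipschitz domain $\Omega$. First, harmonic
measure and $\Ha$ are mutually absolutely continuous on $\partial\Omega$
(Dahlberg \cite{Da}). Second, for a Borel set $E\subset\partial\Omega$, the
function $z\mapsto\PP_z(X_{\tau_\Omega}\in E)$ has non-tangential limit $1$ at
almost every point of $E$ (Hunt and Wheeden \cite{HW}). Both results are local,
and so they pass from bounded domains to regions below a graph. The next
proposition is a routine consequence of the first, and we include a proof for
completeness.

\begin{prop}\label{lip}
If $D$ is a Lipschitz domain, then almost surely on $\{\tau<\infty\}$ the
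boundary has a tangent plane at $X_\tau$, and $\A$ is the closed hemisphere on
the inner side of that plane.
\end{prop}

\begin{proof}
The tangent plane at $x=X_\tau$ exists by the theorems of Rademacher and
Dahlberg. Let $H$ be the open half-space to which $(D-x)/\rho$ converges
locally as $\rho\to0$. Clearly $\A\subset\overline H$.

By the exterior cone condition, the event
\begin{equation}\label{nt}
|X_{\tau_n}-X_\tau|\leq2\dist(X_{\tau_n},\partial D)
\end{equation}
has conditional probability bounded away from zero given
$\mathcal F_{\tau_n}$. L\'evy's zero--one law, applied for each $k$ to the
union of these events over $n\geq k$, shows that \eqref{nt} holds infinitely
often, almost surely.

Fix a unit vector $v$ and an open circular cone $\Gamma'$ with axis $v$, both
from countable dense families. Put
$u(z)=\PP_z(\tau<\infty,\ X_t\notin X_\tau+\Gamma'\text{ for all }t<\tau)$.
By Lemma \ref{levy}, $u(X_{\tau_n})\to1$ almost surely on
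$\{\A\cap\overline{\Gamma'}=\emptyset\}$.

Suppose that $v\in H$, and put $\rho_n=|X_{\tau_n}-x|$. By \eqref{nt}, along a
subsequence, $(X_{\tau_n}-x)/\rho_n$ converges to a point $z\in H$. For any
$\kappa>0$, a Brownian motion issued close enough to $z$ follows the polygonal
line $z\to v\to-v$ to within $\kappa$, with probability bounded away from zero.
For small $\kappa$ and large $n$, such a path passes within $\kappa$ of $v$ and
only then leaves $(D-x)/\rho_n$, at distance $O(\kappa)$ from the origin. It
therefore visits the translate of $\Gamma'$ at its exit point. So
$u(X_{\tau_n})$ does not tend to $1$.

Hence $\A$ meets $\overline{\Gamma'}$ whenever $v\in H$. Since $\A$ is closed,
it contains $\Sp_{d-1}\cap\overline H$.
\end{proof}

To apply Theorem \ref{quant}, we must be able to remove the part of $K$ that is
near the starting point.

\begin{lem}\label{remove}
There is $\delta_0=\delta_0(d,\beta)\in(0,1/2)$ such that, if $0\in D$ and
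$\PP_0(\tau<\sigma_4)\leq\delta_0$, then
\[
\PP_0(T_{K\cap B(0,1)}<\infty)\leq C\,\PP_0(\V).
\]
\end{lem}

\begin{proof}
Let $0<|w|<1$, $h=|w|/4$, $x=w+he$ and $Q=B(x,\beta^2h)$. The ball
$B(x,\beta h)$ lies in $\{2h<|z|<6h\}$. Applying \eqref{hitlow} in $B(0,6h)$
gives $\Cp(K\cap B(x,\beta h))\leq C\delta_0h^{d-2}$. On $Q$ we have
$G_{B(0,4)}(0,\cdot)\geq ch^{2-d}$, while
\[
\int_Q\big(G_{B(0,4)}(0,z)-g(z)\big)_+\,{\rm d}z
\leq\EE_0\Big[\int_\tau^{\sigma_4}\mathbf 1_Q(X_t)\,{\rm d}t;\ \tau<\sigma_4\Big]
\leq C\delta_0h^2 .
\]
So $Q$ is $ch^{2-d}$-filled if $\delta_0$ is small. Lemma \ref{descent} with
$\lambda=\beta$, together with \eqref{hit}, gives
\[
\PP_0(T_{K\cap B(w,\beta h)}<\infty)\leq Ch^{2-d}\Cp(K\cap B(w,\beta h))
\leq C\,\nu(\{z:|w|/4<|z|<2|w|\}).
\]
Each dyadic annulus in $B(0,1)$ is covered by at most $C$ balls $B(w,\beta h)$
centred in it. Summing over these balls and over the annuli completes the
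proof.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{main} and \ref{which}]
We may suppose that $D$ is connected. Let $\mathcal G$ be the event that
$\tau<\infty$, $X_\tau\in\Sigma$, and $\A$ is a closed hemisphere with equator
parallel to the tangent plane of $\Sigma$ at $X_\tau$. We first prove that
\begin{equation}\label{goal}
\{\tau<\infty,\ \A\neq\Sp_{d-1}\}\subset\mathcal G\qquad\text{almost surely}.
\end{equation}
This gives Theorem \ref{main} and part (ii) of Theorem \ref{which}.

If $\A\neq\Sp_{d-1}$, then $\A$ misses $\overline\Gamma$ for some $e$ and
$\beta$ taken from fixed countable dense sets. So, if \eqref{goal} fails, there
is a choice of $e$ and $\beta$ for which, with positive probability, some shift
of the path belongs to the hereditary event
\[
\mathcal E=\{\tau<\infty\}\setminus(\V\cup\mathcal G).
\]
By Lemma \ref{levy}, for every $\eta\in(0,1/2)$ there is a point of $D$ from
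which $\mathcal E$ has probability at least $1-\eta$. Translate this point to
the origin. Then
\[
\PP_0(\V)\leq\eta,\qquad\PP_0(\mathcal G)\leq\eta,\qquad
\PP_0(\tau<\infty)>\delta_0 .
\]
The number $\sup\{s>0:\PP_0(\tau<\sigma_s)\leq\delta_0\}$ is positive and
finite. After a dilation it equals $4$, and then
\[
\PP_0(\tau<\sigma_4)\leq\delta_0<\PP_0(\tau<\sigma_8).
\]

By Lemma \ref{remove}, the exit times from $D$ and from $D\cup B(0,1)$ differ
with probability at most $C\eta$. In particular, the event $\V$ for the larger
set has probability at most $C\eta$. Theorem \ref{quant}, applied to that set,
provides a Lipschitz domain $\Omega\ni0$ with
\[
\PP_0(\tau=\tau_\Omega<\infty)\geq\delta_0-C\eta .
\]
On this event the law of $X_\tau$ is rectifiable, by Dahlberg's theorem, and it
is absolutely continuous with respect to $\omega$. It is therefore carried by
$\Sigma$. Proposition \ref{lip} now shows that $\mathcal G$ holds almost surely
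on this event. Hence $\eta\geq\delta_0-C\eta$. Since $C$ and $\delta_0$ depend
only on $d$ and $\beta$, this is false for small $\eta$, and \eqref{goal} is
proved.

In view of \eqref{goal}, part (i) of Theorem \ref{which} will follow once we
show that, for every Lipschitz graph $L$,
\begin{equation}\label{goal2}
\PP_z(\tau<\infty,\ \A=\Sp_{d-1},\ X_\tau\in\Sigma\cap L)=0,\qquad z\in D.
\end{equation}
Put $E=K\cap L$, and note that $\tau=T_E$ when $X_\tau\in L$. Let $\mathcal S$
be the event that $T_E<\infty$ and that the directions of approach at time
$T_E$ fill the sphere. The function $f(z)=\PP_z(\mathcal S)$ is harmonic off
$E$, so $W=\{z\notin E:f(z)>1/2\}$ is open.

For $z\notin L$, Proposition \ref{lip}, applied to the side of $L$ containing
$z$, gives $f(z)\leq1-\PP_z(X_{T_L}\in E)$. By the theorems of Rademacher,
Dahlberg and Hunt--Wheeden, there is a Borel set $E'\subset E$ with
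$\Ha(E\setminus E')=0$ such that, at each $x\in E'$, the graph $L$ has a
tangent plane and $f$ has non-tangential limit zero from both sides.

For such $x$, the set $W\cap B(x,2r)$ lies within distance $o(r)$ of the
tangent plane as $r\to0$. The probability of travelling inside $W$ from
$\partial B(x,r)$ to $\partial B(x,r/2)$ therefore tends to zero, uniformly in
the starting point. Multiplying over dyadic scales, we get
\[
\PP_z(\tau_W<\infty,\ X_{\tau_W}\in B(x,r))=o(r^d),\qquad z\in W,\ x\in E'.
\]
A finite measure gives no mass to the set of points at which its density with
respect to Lebesgue measure is zero. Hence
$\PP_z(\tau_W<\infty,\ X_{\tau_W}\in E')=0$ for all $z\in W$.

On $\mathcal S$, martingale convergence gives $f(X_t)\to1$ as $t\uparrow T_E$.
So there is a rational time after which the path stays in $W$ until it leaves
$W$ at time $T_E$. By the Markov property at rational times,
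$\PP_z(\mathcal S,\ X_{T_E}\in E')=0$. Finally
$\omega(\Sigma\cap(E\setminus E'))=0$, because $\omega$ is absolutely
continuous with respect to $\Ha$ on $\Sigma$. This proves \eqref{goal2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inout}]
A finite right endpoint of $I$ is the first visit to $K$ after any rational
$q\in I$. The claim for right endpoints thus follows from Theorem \ref{main}
and the Markov property at $q$.

For a left endpoint $a>0$, take rationals $0<p<a<q$ with $q\in I$. Then $q-a$
is the first visit to $K$ of $(X_{q-s},0\leq s\leq q-p)$. By duality, for fixed
$p$ and $q$ the law of this reversed path is absolutely continuous with respect
to that of Brownian motion issued from Lebesgue measure. So Theorem \ref{main}
applies to it as well.
\end{proof}

\end{document}
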